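# Massless phase of the $XXZ$ chain in a staggered magnetic field of arbitrary strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $S=1/2$ $XXZ$ chain in a staggered magnetic field of any strength is massless in an open interval of anisotropies next to its ferromagnetic phase. This establishes the existence of the phase, and of the transition out of it, that Okamoto and Nomura [1996 *J. Phys. A: Math. Gen.* **29** 2279] analysed through the sine-Gordon model.

---

Okamoto and Nomura (ON) [1], following Alcaraz and Malvezzi (AM) [2], considered the zero-temperature transitions of the periodic chain

$$H=-\frac12\sum_{i=1}^M\left\{\sigma_i^x\sigma_{i+1}^x+\sigma_i^y\sigma_{i+1}^y+\Delta\sigma_i^z\sigma_{i+1}^z+2(-1)^ih_{\rm s}\sigma_i^z\right\}\tag{1}$$

with $M$ even and $h_{\rm s}\ge0$. The proposed phases are a massive antiferromagnet (AF), a massless phase (ML) and, for $\Delta>\Delta_{\rm F}=\sqrt{1+h_{\rm s}^2}$, a ferromagnet (FE). ON argued that the AF–ML transition at $h_{\rm s}\ne0$ is of Kosterlitz–Thouless (KT) type. They also explained that phenomenological renormalization can misplace it, because the gap is of order $1/M$ throughout the ML region.

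Both arguments presuppose that the ML phase survives at $h_{\rm s}\neq0$. The evidence consists of a scaling argument [3], exact diagonalization [2], and the recent first-order perturbation theory and numerical work of Zhang and Song [4]. To our knowledge there is no proof at any point with $h_{\rm s}\ne0$ and $\Delta<\Delta_{\rm F}$. The field destroys integrability and removes the Lieb–Schultz–Mattis obstruction to a gap [5]. The recent rigorous results [6,7] concern $h_{\rm s}=0$. Constructive fermionic methods [8] work near $\Delta=0$, where the field is relevant. Proofs of KT phases such as [9–11] use Gaussian structure or correlation inequalities that are not known here.

Let $E_M(s)$ be the lowest energy with total $S^z=s$, and let $E_M=E_M(s_0)$ be the ground-state energy.

**Theorem.** *For every $h_{\max}$ there is $\varepsilon_0>0$ with the following property. If $0\le h_{\rm s}\le h_{\max}$ and $\varepsilon=\Delta_{\rm F}-\Delta\in(0,\varepsilon_0)$, then for every integer $s$ and all sufficiently large even $M$,*

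$$0\le E_M(s_0+s)-E_M(s_0)\le\varepsilon^{0.3}\,\frac{s^2}{M}.\tag{2}$$

*Moreover, the magnetization curve of the infinite chain has no plateau at zero magnetization.*

Thus a massless strip separates the AF and FE phases at every field. It includes the isotropic ferromagnet in a weak staggered field, and it reaches arbitrarily large $\Delta$. Since the gap at $\Delta=0$ is $2h_{\rm s}$ [2], a massive-to-massless transition occurs for every $h_{\rm s}>0$. We do not determine its position or prove its KT character. The expected value $s_0=0$ is neither assumed nor proved.

The proof represents the chain by an exclusion process with a weak potential. We cut space-time into large bricks and show that the weight of almost every brick is nearly independent of the particle numbers passing through it. A multiscale argument then removes the effect of these numbers being integers. Constants $C,c>0$ depend only on $h_{\max}$ unless stated otherwise, and $\varepsilon$ is always small.

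&nbsp;

First we introduce the exclusion process. Put $q=\Delta_{\rm F}+h_{\rm s}$ and $\eta_i=(1+\sigma_i^z)/2$. Dropping a constant,

$$H=\sum_i(K_i+\varepsilon V_i),\qquad V_i=\frac12\Big[\sigma_i^z\sigma_{i+1}^z+\Big(\frac{q-1}{q+1}\Big)^2\Big].\tag{3}$$

Here $K_i\ge0$ annihilates parallel spins. On the two states with one particle, on the even or the odd site of the bond, it has diagonal entries $1/q$ and $q$ and off-diagonal entries $-1$.

In the *reference process* a particle jumps to an empty neighbour at rate $q$ from an odd site and at rate $1/q$ from an even site. Let $\gamma_i(\eta)$ and $\mathcal L_i$ be the rate and generator on bond $i$. Put $z_i=q$ on even sites and $z_i=1/q$ on odd sites. The product measure $\pi_\rho$ of mean density $\rho$, with occupation odds proportional to $z_i$, is reversible. Conditioning it on the particle number gives the *canonical* measure. For any of these measures $K_i=-\pi^{1/2}\mathcal L_i\pi^{-1/2}$. For a probability measure $\mu=f\pi$ we write

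$$\mathcal E_i(f,g)=-\pi(f\mathcal L_ig),\qquad D_i(\mu)=\mathcal E_i(\sqrt f,\sqrt f)=\langle\sqrt\mu,K_i\sqrt\mu\rangle .$$

The sums over the bonds inside an interval $I$ are denoted $K_I,V_I,H_I,D_I$, and $N_I$ is the particle number in $I$. The kernel of $K_I$ is spanned by the square roots of the canonical measures, which are AM's exact states. Let $P_I$ project on this kernel, and let $\Pi_I$ resample $I$ canonically. Relative entropy is denoted by $\mathrm{Ent}$.

**(A)** *If $I$ has $d$ sites and $x,y\in I$, then*

$$\sum_{\eta:\,\eta_x=1,\eta_y=0}\Big(\sqrt{z_y\mu(\eta)}-\sqrt{z_x\mu(\eta^{xy})}\Big)^2\le Cd\,D_I(\mu),\tag{4}$$

$$K_I\ge cd^{-2}(1-P_I),\qquad \mathrm{Ent}(\mu|\Pi_I\mu)\le Cd^2\log d\;D_I(\mu),\tag{5}$$

*where $\eta^{xy}$ is $\eta$ with sites $x,y$ exchanged. The bounds (5) also hold for resampling one sublattice of $I$. For even $d$,*

$$\tfrac14K_I+\varepsilon V_I\ge c\varepsilon(N_I-d/2)^2/d-C(\varepsilon+\varepsilon^{4/3}d).\tag{6}$$

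Inequality (4) is a moving-particle estimate [12]. An exchange of $i$ and $i+2$ preserves $\pi$, and is a product of three nearest-neighbour exchanges, each changing $\pi$ by a bounded factor. An exchange within a sublattice is a product of at most $d$ exchanges $(i,i+2)$, each used at most twice. For opposite sublattices we conjugate by one nearest-neighbour exchange. The Cauchy–Schwarz inequality gives (4).

For (5) we use a theorem of Cryan, Guo and Mousa [13]. For a strongly log-concave measure on $N$-element sets, deleting a uniformly chosen element contracts relative entropy by the factor $1-1/N$. The canonical measure qualifies, since its generating polynomial is a rescaled elementary symmetric polynomial. The relative entropy is therefore at most $N$ times that of the position of one particle given the others.

We may take $N\le d/2$, using holes otherwise. The position then has at least $d/2$ values of comparable probability, so its relative entropy is at most $C\log d$ times the conditional variance of $\sqrt f$. The mean of this variance is at most $C/(Nd)$ times the left side of (4) summed over $x,y$. This proves the entropy bound. Linearizing the contraction about $f=1$ gives the gap bound in the same way.

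For (6) we need two canonical moments. The number $j$ of particles on even sites has a law obeying $p(j)b(j)=p(j+1)a(j+1)$, where

$$a(j)=j(d/2-N+j),\qquad b(j)=q^2(d/2-j)(N-j).$$

The quadratic $b-a$ has derivative at most $-d$ on the allowed range. It vanishes at the mean $j_0$ of $j$ under $\pi_{N/d}$. The identities $\mathbb E(b-a)=0$ and $\mathbb E[(j-j_0)(b-a)]=-\mathbb Eb$ give $\mathbb E(j-j_0)^2\le Cd$ and $|\mathbb E(j-j_0)|\le C$.

Given $j$, the two sublattices are independent and uniform. Then $V_I$ has variance $O(d)$, and its mean is a quadratic in $j$ with derivatives $O(1)$ and $O(1/d)$. So the canonical variance of $V_I$ is $O(d)$, and its canonical mean is $\bar V=d\,\pi_{N/d}(V_i)+O(1)$. If the odds of $\pi_\rho$ are $tz_i$, then

$$2\pi_\rho(V_i)=(2\rho-1)^2+\Big(\frac{q-1}{q+1}\Big)^2-\Big(\frac{q-q^{-1}}{2\Delta_{\rm F}+t+t^{-1}}\Big)^2,$$

which lies between $(2\rho-1)^2$ and $C(2\rho-1)^2$.

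Let $d\le c\varepsilon^{-1/3}$, let $\psi$ be a unit vector with $N$ particles, and put $y=\|(1-P_I)\psi\|$. By (5),

$$\langle\tfrac14K_I+\varepsilon(V_I-\bar V)\rangle\ge(cd^{-2}-2\varepsilon d)y^2-C\varepsilon\sqrt d\,y\ge-C\varepsilon .$$

This is (6) for short intervals. For longer ones we sum over pieces of length of order $\varepsilon^{-1/3}$ and use convexity of the square.

&nbsp;

Next we show that cutting the chain releases very little energy. Intervals in energy estimates consist of whole two-site cells.

**(B)** *There is $e_\infty\le0$ such that, for every $I$ and every large $M$,*

$$H_I\ge e_\infty|I|-C\varepsilon^{2/3},\qquad E_M\le e_\infty M+C\varepsilon^{2/3}.\tag{7}$$

Let $U(n)+\varepsilon$ be the lowest energy of an open chain of even length $n$. Then $0\le U(n+n')-U(n)-U(n')\le C$, and the trial state $\sqrt{\pi_{1/2}}$ gives $U\le0$. Hence $e_\infty=\lim U(n)/n\le0$ exists, and $b(n)=ne_\infty-U(n)$ is nonnegative and bounded.

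Let $d$ be an even integer nearest to $\varepsilon^{-1/3}$. Call $n\ge4d$ *admissible* if $U(n)-U(n-2d)\le C_1\varepsilon$. These increments are at least $U(2d)\ge-C\varepsilon$. Their sum over $n\le M$ telescopes and is bounded above uniformly in $M$. For large $C_1$, fewer than a quarter of the lengths are therefore inadmissible, so every large even $M$ is a sum of two admissible lengths. We claim that

$$E_{n+n'}\le U(n)+U(n')+C\varepsilon^{2/3}\qquad(n,n'\text{ admissible}).\tag{8}$$

This gives the second part of (7). For the first, choose $n$ with $b(n)\ge\sup b-\varepsilon$. If $n<4d$, then $b(n)\le C\varepsilon$ by (6). Otherwise $n$ is admissible, and $U(2n)\le E_{2n}$ gives $b(2n)\ge2b(n)-C\varepsilon^{2/3}$. In both cases $\sup b\le C\varepsilon^{2/3}$.

To prove (8), let $\psi$ be a product of ground states of the two open chains, each with definite particle number. By admissibility, each of the four end pieces of $2d$ sites has energy at most $C\varepsilon$. By (6), each piece has $\langle K\rangle\le C\varepsilon$, and each half of a piece has $\langle(N-d/2)^2\rangle\le Cd$. By (5), each piece lies in the kernel of its $K$ with probability at least $1-C/d$. The canonical moments then give $\|V_{\rm end}\psi\|^2\le Cd$, where $V_{\rm end}$ is the potential on the four pieces.

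Join the chains into a ring, with a hopping phase $\alpha$ at one junction. Let $P_r$ project on the kernel of all the $K_i$ inside the two intervals of $2r$ sites centred at the junctions. As in the cutoff method of [14], we average these decreasing projections:

$$\phi=O\psi,\qquad O=d^{-1}\sum_{r=d}^{2d-1}P_r.$$

For $r=d$ or $2d$, average $\|P_r\psi\|^2$ over $\alpha$. This removes the terms that transfer particles across the first junction, and number conservation removes those at the second. What remains is $\sum p(N_1,\dots,N_4)\kappa(N_1,N_2)\kappa(N_3,N_4)$. Here $p$ is the probability that the four ends of length $r$ are in canonical states with these numbers, and $\kappa(N_1,N_2)$ is the canonical probability that $N_1+N_2$ particles split in this way.

By the local limit theorem, $\kappa\le Cd^{-1/2}$ when both densities lie in $[1/4,3/4]$. Also $\kappa\ge cd^{-1/2}$ when both numbers are within $C\sqrt d$ of $r/2$. Chebyshev's inequality therefore gives, on average over $\alpha$,

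$$c/d\le\|P_{2d}\psi\|^2\le\|\phi\|^2\le\|P_d\psi\|^2\le C/d.\tag{9}$$

The terms $K_i$ at the junctions annihilate $\phi$. Up to $C\varepsilon\|\phi\|^2$, its excess energy is thus $\langle\phi,[H_0,O]\psi\rangle$, where $H_0$ describes the two open chains.

A bond $i$ leaving one of the intervals of radius $r$ commutes with $P_{r'}$ for $r'<r$ and annihilates it for $r'>r$. Its kinetic contribution is at most $2x_iy_i/d+y_i^2/d^2$, where

$$x_i=\|K_i^{1/2}\psi\|,\qquad y_i=\|K_i^{1/2}P_r\psi\|\le C\|(P_r-P_{r+1})\psi\|.$$

We have $\sum x_i^2\le C\varepsilon$ and $\sum y_i^2\le C\|P_d\psi\|^2$. The potential contributes at most $\varepsilon(Cd\|\phi\|^2+\|\phi\|\|V_{\rm end}\psi\|)$. By (9), the averaged excess is $O(d^{-3})$, so for some $\alpha$ the normalized excess is $O(d^{-2})$. Removing the phase cannot raise the ground-state energy, since the off-diagonal elements of $H$ are nonpositive. This proves (8).

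&nbsp;

Let us now turn to the dynamics. We fix the scales

$$\ell=\lfloor\varepsilon^{-1/2.98}\rfloor,\qquad T=\ell^{1.9},\qquad\tau=\ell^{1.99},\qquad m=\lfloor\ell^{0.8}\rfloor,$$

and $o(1)$ refers to $\ell\to\infty$ until the last step of the proof. For a process with history-dependent rates $\tilde\gamma_i$, the *cost* of bond $i$ is

$$A_i=\mathbb E[\tilde\gamma_i\log(\tilde\gamma_i/\gamma_i)-\tilde\gamma_i+\gamma_i].$$

We need two local entropy inequalities of the kind introduced by Fritz [15]. Take concentric intervals $I_r$ of radius $r$, radii $r_-<r_+\le C\ell$ with $r_+-r_-\ge c\ell$, and $\lambda\ge\sqrt\ell$. Put $\omega_r=e^{-(r-r_-)/\lambda}$ for $r_-\le r\le r_+$, and $\omega_{r_++1}=0$. A bar denotes the average over $r$ with weights $\omega_r-\omega_{r+1}$.

**(C)** *(i) For any such process and $\rho\in[1/4,3/4]$, let $G_r$ be the entropy of the marginal on $I_r$ relative to $\pi_\rho$. Then*

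$$\frac{d\bar G}{dt}\le C\sum_{i\subset I_{r_++1}}A_i+C\log\ell\,\big(\lambda^{-2}\bar G+e^{-c\ell/\lambda}\big).\tag{10}$$

*(ii) Run the reference process and keep a record that is updated only by jumps on bonds disjoint from $I_{r_+}$. Let $\mu$ be the joint law of the record and the configuration, and put $F_r=\mathrm{Ent}(\mu|\Pi_{I_r}\mu)$. With $\bar D$ the average of $D_{I_r}(\mu)$,*

$$\frac{d\bar F}{dt}\le-2\bar D+C\log\ell\,\big(\lambda^{-2}\bar F+e^{-c\ell/\lambda}\big).\tag{11}$$

By approximation we may take all densities positive. Suppose that $g$ and $g/a$ are probability densities, $a\le C\ell^2$ and $|\theta|\le2/\lambda$. From $-4\mathcal E_i(u,u')\le\mathcal E_i(u-u',u-u')$ we obtain

$$-\mathcal E_i(\sqrt g\,a^{-\theta},\sqrt g\,a^{\theta})\le C\pi\big(g(a^\theta-a^{-\theta})^2\big)\le C\lambda^{-2}\log\ell\;\pi(g\log a).\tag{12}$$

The last step uses $a(a^\theta-a^{-\theta})^2\le C\theta^2\log\ell\,(a\log a-a+1)$. Below, $\theta=e^{1/\lambda}-1$.

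For (i), let $f_r$ be the marginal density and $\nabla_i$ the change under a jump. Then $dG_r/dt=\sum_i\mathbb E[\tilde\gamma_i\nabla_i\log f_r]$. For every $u>0$, Young's inequality gives

$$\mathbb E[\tilde\gamma_i\nabla_i\log u]\le A_i+\mathbb E[\mathcal L_iu/u].$$

Taking $u=f_r$, a bond inside $I_{r_-}$ contributes at most $A_i$. A bond leaving $I_r$, with $r<r_+$, contributes

$$(2+2\theta)\sum_{r'>r}(\omega_{r'}-\omega_{r'+1})\,\mathbb E[\tilde\gamma_i\nabla_i\log u_{r'}],\qquad u_{r'}=(f_{r'}f_r^\theta)^{1/(2+2\theta)} .$$

By Hölder's inequality in the sites outside $I_{r+1}$, the quantity $\mathbb E[\mathcal L_iu_{r'}/u_{r'}]$ is largest at $r'=r+1$. There it has the form (12), with $g=f_{r+1}$, $a=f_{r+1}/f_r\le C$ and $\pi(g\log a)=G_{r+1}-G_r$. A bond leaving $I_{r_+}$ contributes at most $\omega_{r_+}(A_i+C)$. Summation by parts gives (10).

For (ii), a bond contributes $-\mathcal E_i(f,\log(f/\Pi_{I_r}f))$ to $dF_r/dt$. Updates disjoint from $I_r$ commute with $\Pi_{I_r}$ and cannot increase $F_r$. Bonds inside $I_r$ contribute $-\mathcal E_i(f,\log f)\le-4D_i$.

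For a bond leaving $I_r$ put $g=\Pi_{I_{r-1}}f$ and $a=g/\Pi_{I_r}f$. Then $\pi(g\log a)=F_r-F_{r-1}$. Also $a\le C\ell^2$, since nonzero canonical probabilities of the two end spins are at least $c\ell^{-2}$. Convexity gives $\mathcal E_i(f,\log f)\ge\mathcal E_i(g,\log g)$. For $r<r_+$ the bond therefore contributes to $d\bar F/dt$ at most

$$-2\omega_{r+1}D_i-\omega_{r+1}\mathcal E_i\big(g,\log(\sqrt g\,a^\theta)\big).$$

Since $-\mathcal E_i(g,\log u)\le-\mathcal E_i(g/u,u)$, (12) applies. For $r=r_+$ the contribution is at most $-\omega_{r_+}\mathcal E_i(g,\log a)\le C\omega_{r_+}\log\ell$. Summing gives (11).

&nbsp;

We can now define the bricks. Choose sites $x_j$, with $j$ modulo an even number $L$, whose spacings lie between $\ell$ and $2\ell$. Put $\beta=L'T$, where $L'$ is an even integer nearest to $M^3/T$. The trace $Z(s)$ of $e^{-\beta H}$ in the sector $S^z=s$ is the integral over periodic reference paths with the extra weight $e^{-\varepsilon\int\sum_iV_i\,dt}$. Let $\mathbb P$ be the normalized path measure in the sector $s_0$.

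For $j+k$ even, the brick $B=(j,k)$ lies between $x_{j-1}$ and $x_{j+1}$. Its top is a horizontal cut at an independent uniform time $t_B\in[(k+\frac23)T,(k+1)T]$. Its stepped bottom consists of halves of the tops of $(j\pm1,k-1)$. The vertical segments separating bricks are *walls*. We record the configuration on every cut and the history of every wall site, including the bond used by each jump. Given these data, the path weight factorizes over bricks.

In the middle of each half-top $e$ choose a *window* of $m$ consecutive even sites, and let $n_e$ be its particle number. Order its sites uniformly at random, subject to the occupied ones coming first. The *background* consists of the cut times, wall histories, orderings and spins on the cuts outside the windows. Given the background, the $n_e$ have weight

$$\prod_BW_B(n).\tag{13}$$

Here $W_B$ is the path weight of $B$ multiplied by $\binom m{n_e}$ for each of its two top windows. It depends on four numbers, whose top sum minus bottom sum is fixed by the background, and it is zero if one of them is out of range. Walls, windows and bricks are the vertices, edges and faces of a square lattice on a torus. We give its edges unit length and orient them from left to right.

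Fix a large $R$ and a small $\delta$, to be chosen independently of $\ell$. We call $B$ *smooth* if

$$W_B(n+v)\ge(1-\delta)W_B(n)\tag{14}$$

for all integer changes with $|v_e|\le4R$ and equal top and bottom sums. Otherwise it is *rough*.

Let $I_B$ extend about $\ell$ sites beyond each side of $B$. We construct the reference process on $I_B$ from Poisson clocks, which send a lone particle on a bond to its even site at rate $q$ and to its odd site at rate $1/q$. Common clocks preserve the sitewise order of two configurations and never increase the number of discrepancies.

For a site $y$, let $\eta^\pm$ evolve on $[y-\ell/10,y+\ell/10]$ with the end sites kept full or empty. Every evolution with the same clocks and initial data in this interval lies between them. A run of duration $2T$ is *$\rho$-typical* if at all times:

(a) $\eta_y^+=\eta_y^-$ for every $y$ whose interval lies in $I_B$;

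(b) any $n$ consecutive sites of a sublattice contain their $\pi_\rho$-mean number of particles to within $\ell^{0.05}\sqrt n$.

A configuration is *exceptional* if, for every $\rho\in[1/4,3/4]$, the run started from it fails to be $\rho$-typical with probability greater than $1/\ell$. The brick $(j,k)$ is exceptional if its configuration on $I_B$ at time $(k-1)T$ is. For every such $\rho$,

$$\pi_\rho(\text{exceptional})\le\exp(-\ell^{0.04}).\tag{15}$$

Indeed, start from $\pi_\rho$ and apply (10) to $\eta^\pm$, with zero costs, $\bar G(0)=0$ and $\lambda=\ell^{0.955}$. This gives $\bar G\le\exp(-c\ell^{0.045})$. By Pinsker's inequality and the ordering, a discrepancy next to $y$ at a given time is equally unlikely, up to a change of $c$. A discrepancy at $y$ can only arise from such a neighbour, at a bounded rate. Condition (b) fails at a given time with probability at most $\exp(-c\ell^{0.1})$ by Hoeffding's inequality, and the total jump rate is $O(\ell)$. Integration over time and Markov's inequality give (15).

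**(D)** *Suppose that $B=(j,k)$ is not exceptional and that, from time $(k-1)T$ on, the bonds in $I_B$ have the reference rates. Then, uniformly in the rates elsewhere, $B$ is rough with probability $o(1)$.*

By (a) we may use the isolated process on $I_B$. The potential changes $W_B$ by a factor $e^{O(\varepsilon\ell T)}=1+o(1)$, so we may omit it. It suffices to treat one change $v$.

Run a second copy with the same clocks. At the two bottom cuts, replace $n_e$ by $n_e+v_e$ in this copy, using the orderings and skipping the change if it is out of range. Let $J$ be the sites of $B$ at distance at least $\ell/4$ from its side walls. On a typical run the change is in range, and the copies differ only inside $B$, on at most $8R$ sites of $J$. In both copies we record the history outside the interior of $B$, including the bottom orderings and the *unmodified* bottom data.

Apply (11) to each copy from time $kT$, with $I_{r_-}\supset J$ and $\lambda=\ell^{0.98}$. To bound $F_r$, cut $I_r$ into $O(\ell^{0.1})$ blocks of length at most $\ell^{0.9}$. Given the block particle numbers, the canonical measure is a product. Tensorization and (5) bound this part of the entropy by $C\ell^{1.8}\log\ell\,D_{I_r}$.

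The remaining part is at most the mean of $-\log\pi_\rho(\text{block numbers})$. By (b) and Stirling's formula this quantity is $O(\ell^{0.2})$ on typical runs, and it is always $O(\ell)$. Hence

$$\bar F\le C\ell^{1.8}\log\ell\,\bar D+C\ell^{0.2},\qquad d\bar F/dt\le-\bar D+C\ell^{-1.75}.$$

Initially $\bar F\le C\ell$. It follows that $\bar F\le C\ell^{0.2}$ after time $T/2$, and that $\int\bar D\,dt\le C\ell^{0.2}$ over the range of $t_B$. For all but a fraction $o(1)$ of the values of $t_B$, both copies therefore satisfy

$$D_J\le\ell^{-1.65}.\tag{16}$$

Fix such a value, and let $Y$ be the record together with the top configuration outside $J$. Partition $J$ into $O(\ell^{0.2})$ *cells*, each consisting of between $m$ and $2m$ consecutive sites of one sublattice, with the top windows among them. By (5) and (16), making every cell uniform given its particle number changes either law by $O(m\ell^{-0.825})=o(1)$ in total variation.

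Let $\nu(Y,\mathbf n)$ be the law of $Y$ and the cell numbers in either copy. Let $\mathbf n'$ result from moving one particle from cell $a$ to cell $b$, and denote the cell densities of $\mathbf n,\mathbf n'$ by $\rho,\rho'$. Apply Cauchy–Schwarz to (4) and average over $x\in a$, $y\in b$. This gives

$$\sum_{Y,\mathbf n}\big|z_b\rho_a(1-\rho_b)\nu(Y,\mathbf n)-z_a(1-\rho_a')\rho_b'\,\nu(Y,\mathbf n')\big|\le C\ell^{-0.325}.$$

By (b), outside probability $O(1/\ell)$ both coefficients equal the same positive constant to within $O(\ell^{-0.35})$. So one transfer changes $\nu$ by $O(\ell^{-0.325})$.

Now add to $\mathbf n$ an independent vector of sum zero, whose coordinates other than the last are independent and uniform on $\{0,\dots,\lfloor\ell^{0.05}\rfloor\}$. This takes $O(\ell^{0.25})$ transfers and changes $\nu$ by $o(1)$. It also makes any two vectors with equal sums and distance $O(R)$ indistinguishable up to $O(R\ell^{-0.05})$. By the coupling, the law $\nu$ of the second copy is therefore within $o(1)$ of that of the first with $v$ added to the top windows.

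Since the cells are nearly uniform, the same holds for the joint laws of $Y$, the other top spins, the top orderings and the top window numbers. At corresponding points these laws have densities $W_B(n+v)$ and $W_B(n)$, times a common factor from outside $B$. Hence (14) fails with probability $o(1)/\delta$, which proves (D).

&nbsp;

Next we transfer these estimates to the interacting measure $\mathbb P$.

**(E)** *For large $\ell$ and $M$, let $\mathcal A$ be a set of bricks of diameter at most $2\sqrt L$. If its bricks are at mutual distance at least $10$, then*

$$\mathbb P(\text{all are rough and non-exceptional})\le2(3\delta)^{|\mathcal A|}.\tag{17}$$

*If they are at mutual distance at least $\ell$, then*

$$\mathbb P(\text{all are exceptional})\le2\exp(-c\ell^{0.01}|\mathcal A|).\tag{18}$$

Consider disjoint boxes $I_j\times[t_j,t_j+\tau_j]$ of width $O(\ell)$ in a time slab $[0,t]$ with $t\le M$, and events $\Omega_j$ in these boxes. For a path law $Q$ with marginals $\mu_{t'}$, define

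$$\mathcal C_j(Q)=\int_{t_j}^{t_j+\tau_j}\Big[\sum_{i\subset I_j}A_i+D_{I_j}(\mu_{t'})+\varepsilon\,\mathbb E_Q\frac{(N_{I_j}-|I_j|/2)^2}{|I_j|}\Big]dt'.$$

Suppose that $Q(\Omega_j)\ge0.9$ implies $\mathcal C_j(Q)\ge\Lambda_j$. We claim that

$$\mathbb P\Big(\bigcap_j\Omega_j\Big)\le2\exp\Big[-\sum_j(c\Lambda_j-C\varepsilon^{2/3}\tau_j)\Big].\tag{19}$$

The argument is of Donsker–Varadhan type [16]. Let $\mathcal K$ be the kernel of $e^{-tH}$ restricted to paths in $\Omega=\bigcap\Omega_j$. Let $P^0$ be the stationary reference law in the sector $s_0$. For positive unit vectors $u,u'$ take

$$dQ\propto\frac u{\sqrt\pi}(\eta(0))\,\frac{u'}{\sqrt\pi}(\eta(t))\,e^{-\varepsilon\int\sum V_i}\,(1_\Omega+\vartheta)\,dP^0 .$$

Unless $\Omega$ is null, $Q(\Omega)\to1$ as $\vartheta\to0$.

Girsanov's formula gives $\mathrm{Ent}(Q|P^0)=\mathrm{Ent}(\mu_0|\pi)+\int\sum A_i$. By reversibility the same holds with $\mu_t$ and the costs $A_i^*$ of the time-reversed law. Average the two formulas and use $\mathbb E_{\mu}\log(u^2/\pi)\le\mathrm{Ent}(\mu|\pi)$. This yields

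$$\log\langle u,\mathcal Ku'\rangle\le\vartheta-\int_0^t\sum_i\big[\tfrac12(A_i+A_i^*)+\varepsilon\mathbb E_QV_i\big]dt'.$$

Jensen's inequality, followed by minimization over the mean jump fluxes, gives $\frac12(A_i+A_i^*)\ge D_i(\mu_{t'})$.

At a time when no box is present, the integrand is thus at least $E_M$. Otherwise apply (7), in the state $\sqrt{\mu_{t'}}$, to the intervals between the boxes. Inside the boxes use $\frac12(A_i+A_i^*)\ge\frac14A_i+\frac12D_i$ and (6). Since $e_\infty\le0$ and $\varepsilon^{4/3}\ell\le\varepsilon^{2/3}$, the exponential in (19) bounds $e^{tE_M}\|\mathcal K\|$. Finally, Hölder's inequality gives

$$\mathrm{Tr}\,e^{-(\beta-t)(H-E_M)}\le2^{Mt/\beta}\,\mathrm{Tr}\,e^{-\beta(H-E_M)},$$

and (19) follows.

For (17), use the box $I_B\times[(k-1)T,(k+1)T]$. Let $\Omega_B$ be the event that $B$ is not exceptional and that, given the path, it is rough with probability greater than $\delta$ over the cut times and orderings. Let $Q'$ be $Q$ with the rates in this box replaced by the reference rates. Then $\mathrm{Ent}(Q|Q')\le\mathcal C(Q)$, while $Q'(\Omega_B)=o(1)$ by (D). The entropy inequality

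$$Q(\Omega)\log\big(1/Q'(\Omega)\big)\le\mathrm{Ent}(Q|Q')+\log2\tag{20}$$

allows $\Lambda\to\infty$, whereas $\varepsilon^{2/3}T\to0$. Any $n$ of the events $\Omega_B$ thus occur together with probability at most $2\delta^n$. The separated bricks use independent cut times and orderings, and (17) follows.

For (18), enlarge $I_B$ by about $\ell$ sites on each side to an interval $I$. Use the time interval of length $\tau$ ending at $(k-1)T$. Suppose that $B$ is exceptional with $Q$-probability at least $0.9$, but $\mathcal C(Q)\le c'\ell^{0.01}$ with $c'$ small.

At some time the integrand of $\mathcal C$ is at most $c'\ell^{-1.98}\le2c'\varepsilon\ell$. At that time $\rho=N_I/|I|$ lies in $[1/4,3/4]$ with probability at least $0.9$. Condition on its value, which leaves the later history-dependent rates unchanged. By (5), the conditional law on $I$ has entropy $O(\ell^{0.02}\log\ell)$ relative to $\pi_\rho$, on average over these values of $\rho$.

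By (10) with $\lambda=\ell^{0.997}$, the same bound holds on $I_B$ at time $(k-1)T$. This contradicts (15) and (20). We may therefore take $\Lambda=c'\ell^{0.01}$, and since $\varepsilon^{2/3}\tau=o(\ell^{0.01})$, (18) follows.

&nbsp;

Why should rare rough bricks not pin the integers $n_e$ at long distances? Let us demonstrate that their effect can be removed scale by scale. The organization into scales is inspired by Fröhlich and Spencer [9]. Shifts that are constant on obstacles were used for continuous symmetries in [17,18].

Attach an independent uniform variable $u\in[0,1)$ to each vertex, and put $\zeta=(n,u)$ and $\varphi_e=n_e+\nabla_eu$. A real function $f$ on the vertices acts by

$$\Theta_f:\quad u\mapsto u+f-\lfloor u+f\rfloor,\qquad n_e\mapsto n_e+\nabla_e\lfloor u+f\rfloor .$$

This group action preserves the conservation laws and the product of counting and Lebesgue measure. It sends $\varphi_e$ to $\varphi_e+\nabla_ef$, and integer constants act trivially. We also allow $f$ to increase by an integer $s$ around the chain, in which case $\Theta_f$ raises $S^z$ by $s$.

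Let the $\xi_e$ be independent, with density $w(\xi)\propto\cos^8(\xi/R)$ on $|\xi|<\pi R/2$. Reveal $y_e=\varphi_e+\xi_e$ and put $\chi_e=\cos((y_e-\varphi_e)/R)$. Let $w_B$ be the minimum of $W_B(n')$ over the $n'$ obeying the conservation law of $B$ and $|n'_e-y_e|\le2R$. *Mark* each brick independently with probability $1-w_B/W_B(n)$.

Given the background, the $y_e$ and the marks, (13) becomes a weight for $\zeta$ proportional to

$$\prod_ew(y_e-\varphi_e)\prod_{B\text{ marked}}(W_B-w_B)_+ .\tag{21}$$

A smooth brick is marked with probability at most $\delta$. Pass to a separated subset and use (17). Any $n$ given bricks within diameter $2\sqrt L$ are then all marked and non-exceptional with probability at most $2p_1^n$, where $p_1\to0$ as $\delta\to0$.

A local factor is *neutral* if it is invariant under $\Theta_t$ for every real constant $t$. Factors not known to be neutral are *charged*. Initially the charged factors are those of the marked bricks. Define

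$$r_1=10,\qquad d_k=100\cdot16^kr_k,\qquad r_{k+1}=4d_k .$$

At stage $k$ each charged factor depends only on a disc of radius $r_k$ about its centre. It is *isolated* if no other centre lies within $d_k$. We make up to $k$ attempts to neutralize each isolated factor, at radii $r=r_k,4r_k,\dots,4^{k-1}r_k$, as described below.

Among the non-isolated centres we then choose a maximal set with mutual distances greater than $3d_k$. We assign each non-isolated factor to the nearest chosen centre and multiply the factors in each group. Every group contains its centre and a neighbour within $d_k$, and fits in a disc of radius $r_{k+1}$. All surviving centres are more than $d_k$ apart.

Our shifts must leave the neutral factors already produced unchanged. Around each isolated centre of stage $k$, let $\Phi_k$ collapse the disc of radius $2\cdot4^kr_k$ to its centre. Let it be the identity beyond radius $d_k/2$, with linear radial interpolation between. Its Lipschitz constant is $(1-4^{1-k}/100)^{-1}$. Consequently $\Psi_k=\Phi_{k-1}\circ\dots\circ\Phi_1$ is $2$-Lipschitz, moves points by at most $r_k/4$, and is constant on the disc of each factor neutralized before stage $k$.

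Consider an attempt at radius $r$ on a factor $U$. Let $f_0$ be the radial function that is $1$ up to radius $2r$ and falls linearly to $0$ at $3r$, and put $f=f_0\circ\Psi_k$. Then $f=1$ on the disc of $U$, $f=0$ on the other charged discs, and $|\nabla_ef|\le2/r$.

Let $\Xi$ be the product of the edge factors $w$ in the annulus between radii $3r/2$ and $4r$ that no earlier attempt has absorbed. Only $U$ and $\Xi$ change under $\Theta_{tf}$. Changing variables and averaging over $t\in[0,1]$, we may replace $U\Xi$ in the integral by

$$\Xi_*\int_0^1U(\Theta_{-t}\zeta)\,dt+\int_0^1U(\Theta_{-t}\zeta)\big[\Xi(\Theta_{-tf}\zeta)-\Xi_*\big]dt,\qquad\Xi_*=\min_{0\le t\le1}\Xi(\Theta_{-tf}\zeta).\tag{22}$$

Both terms are nonnegative and depend only on the disc of radius $4r$. The first is neutral and represents *success*. The second represents *failure*. In either case the edge factors in $\Xi$ are now absorbed. The replacement is exact in every sector.

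In probabilistic terms, we move $\zeta$ to $\Theta_{tf}\zeta$ with uniform $t$, and succeed with probability $\Xi_*(\Theta_{tf}\zeta)/\Xi(\zeta)$. Edges that remain unabsorbed keep their original $\chi_e$.

Call the attempt *stiff* if, before the move, $\sum\chi_e^{-2}>Rr^2$ over the edges of $\Xi$. We split the failure term into stiff and *ordinary* failures. Since $\mathbb E\chi_e^{-2}<\infty$, a given annulus is stiff with probability at most $C/R$. These bounds multiply for disjoint annuli, by independence of the $\xi_e$.

If the attempt is not stiff, then $\chi_e\ge1/(r\sqrt R)$. For $|t|\le b=\lfloor\sqrt R/4\rfloor$, each $\chi_e$ keeps at least half its value under $\Theta_{tf}$. Hence

$$\Big|\frac{d^2}{dt^2}\log\Xi(\Theta_{tf}\zeta)\Big|\le\frac{128}R .$$

Let $X$ be the first derivative at $t=0$. Because $b$ is an integer, $\Theta_{\pm bf}$ leaves $U$ unchanged, so it multiplies the total weight by at least $e^{\pm bX-4}$. It also preserves the underlying measure. Given all previous outcomes, the probability of a non-stiff attempt with $|X|>R^{-1/4}$ is therefore at most $2\exp(4-bR^{-1/4})$.

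If instead $|X|\le R^{-1/4}$, failure has probability at most $R^{-1/4}+64/R$. Thus both kinds of failure obey a bound $p_2$ that tends to zero as $R\to\infty$, at every scale.

It remains to count surviving factors. Let $k_0$ be the first stage with $d_{k_0-1}\ge\ell$, so that $r_{k_0}\le\ell^2$. We trace a charged factor backwards to form a tree. If it came from an isolated factor, we record the failed attempts and continue with that factor. If it came from a group, we continue with the factor at the centre and one neighbour as above.

We stop at stage $k_0$ if the disc contains an exceptional brick, and call this a *large leaf*. Otherwise we continue to stage $1$, where the *small leaves* are distinct marked, non-exceptional bricks. The annuli of the recorded attempts are disjoint, because the discs of ancestors are nested and attempts are made only on isolated factors.

The centres of large leaves are more than $r_{k_0}/4$ apart. A fixed fraction of them therefore have discs at mutual distance at least $\ell$. By (18) and a union bound, $n$ given large leaves occur with probability at most $2p_3^n$, where $p_3=\exp(-c\ell^{0.01})$.

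A tree prescribes four kinds of events: two kinds of leaves and two kinds of failures. Its probability is at most the geometric mean of the four bounds. Summing over trees, a given brick is the centre of a charged factor at stage $k$ with probability at most $2a_k$, where

$$a_1=p_1^{1/4},\qquad a_{k+1}=(2p_2^{1/4})^ka_k+Cd_k^2a_k^2+p_3^{1/4}\,1_{\{k+1=k_0\}}.\tag{23}$$

This holds as long as $r_k\le\sqrt L$.

Now $r_{k+1}/r_k\le6400^k$, whereas $r_k$ grows faster than any exponential. Choose $R$ so that $6p_2^{1/4}\le6400^{-20}$. Choose $c_0>0$ so that $3Cc_0d_k^2r_{k+1}^{20}\le r_k^{40}$ for all $k$. Then choose $\delta$ so that $a_1\le c_0r_1^{-20}$, and finally take $\ell$ large. This fixes $\varepsilon_0$. By induction, each term in (23) is at most $c_0r_{k+1}^{-20}/3$, so

$$a_k\le c_0r_k^{-20}.\tag{24}$$

&nbsp;

Finally we let $M\to\infty$ at fixed $\varepsilon$. Stop at the last stage $k$ with $r_k\le\sqrt L$. For large $L$ we have $r_k\ge L^{1/3}$. There are $O(L^4)$ bricks, with a constant depending on $\ell$. By (24), with probability tending to one no charged factor remains.

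Since $\mathbb P(\chi_e<x)\le Cx^9$, all the original $\chi_e$ exceed $L^{-1/2}$ with probability tending to one. Also $\sum_e\chi_e^{-2}\le CLL'$ with probability at least $3/4$. With probability at least $1/2$, no charged factor remains and both bounds hold on the unabsorbed edges.

Let $f_0$ be linear in the spatial coordinate and increase by $s$ around the chain, and put $f=f_0\circ\Psi_k$. Then $|\nabla_ef|\le C|s|/L$, and $\Theta_{\pm f}$ leaves every neutralized factor unchanged. As in Pfister's argument [19], the first-order changes cancel between the two signs. On the event just described, the final weight $\mathcal W$ therefore satisfies

$$\mathcal W(\Theta_f\zeta)\,\mathcal W(\Theta_{-f}\zeta)\ge e^{-Cs^2L'/L}\,\mathcal W(\zeta)^2 .$$

The decompositions (21) and (22) hold in the sectors $s_0\pm s$ with the same nonnegative factors. Take square roots, integrate over $\zeta$, the backgrounds, the $y_e$, the marks and the outcomes, and apply Cauchy–Schwarz. We obtain

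$$Z(s_0+s)\,Z(s_0-s)\ge\tfrac14\,e^{-Cs^2L'/L}\,Z(s_0)^2 .\tag{25}$$

Since $e^{-\beta E_M(s)}\le Z(s)\le2^Me^{-\beta E_M(s)}$, it follows that

$$E_M(s_0+s)+E_M(s_0-s)-2E_M(s_0)\le\frac{Cs^2}{LT}+O(M^{-2})\le\frac{C\ell^{-0.9}s^2}M+O(M^{-2}).$$

Both excitation energies are nonnegative, and $0.9/2.98>0.3$. This proves (2) for small $\varepsilon$.

To exclude a plateau, add $-h\sum\sigma_i^z$ with $h>0$. Spin reversal combined with a translation allows us to take $s_0\ge0$. Cut open the lowest state with $S^z=s_0+s$ and repeat it along the infinite chain. By (2) and (7), its energy per site is at most $e_\infty+(C-2hs)/M$ for large $M$, with $C$ independent of $s$. Choosing $s>C/(2h)$ makes this smaller than $e_\infty$. The ground-state magnetization per site is therefore positive for every $h>0$, which completes the proof.

&nbsp;

**References**

[1] Okamoto K and Nomura K 1996 *J. Phys. A: Math. Gen.* **29** 2279

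[2] Alcaraz F C and Malvezzi A L 1995 *J. Phys. A: Math. Gen.* **28** 1521

[3] den Nijs M P M 1981 *Phys. Rev.* B **23** 6111

[4] Zhang H P and Song Z 2026 arXiv:2609.29728

[5] Oshikawa M, Yamanaka M and Affleck I 1997 *Phys. Rev. Lett.* **78** 1984

[6] Duminil-Copin H, Kozlowski K K, Lammers P and Manolescu I 2026 arXiv:2603.06268

[7] Ryan K 2026 arXiv:2608.21306

[8] Benfatto G, Falco P and Mastropietro V 2014 *Commun. Math. Phys.* **330** 153

[9] Fröhlich J and Spencer T 1981 *Commun. Math. Phys.* **81** 527

[10] Lammers P 2022 *Probab. Theory Relat. Fields* **182** 531

[11] Dario P, van Engelenburg D and Garban C 2026 arXiv:2604.24743

[12] Quastel J 1992 *Commun. Pure Appl. Math.* **45** 623

[13] Cryan M, Guo H and Mousa G 2021 *Ann. Probab.* **49** 506 (arXiv:1903.06081)

[14] Janvresse E, Landim C, Quastel J and Yau H T 1999 *Ann. Probab.* **27** 325

[15] Fritz J 1990 *Commun. Math. Phys.* **133** 331

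[16] Donsker M D and Varadhan S R S 1975 *Commun. Pure Appl. Math.* **28** 1

[17] Richthammer T 2007 *Commun. Math. Phys.* **274** 81

[18] Miłoś P and Peled R 2015 *Commun. Math. Phys.* **340** 1

[19] Pfister C-E 1981 *Commun. Math. Phys.* **79** 181
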